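\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\AGL{AGL}
\DeclareMathOperator\PGL{PGL}
\DeclareMathOperator\PSL{PSL}
\DeclareMathOperator\PSU{PSU}
\DeclareMathOperator\Sp{Sp}
\DeclareMathOperator\GammaL{{\Gamma}L}
\DeclareMathOperator\PGammaL{P{\Gamma}L}
\DeclareMathOperator\POmega{P{\Omega}}
\newcommand\F{{\mathbb F}}
\newcommand\av[2]{\langle #1\rangle_{#2}}
\newcommand\Sum{\sideset{}{^*}\sum}
\newcommand{\col}{\,{:}\,}
\renewcommand{\theenumi}{{\roman{enumi}}}

\title{Monodromy groups of polynomials in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

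\begin{document}

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $p>0$.
We classify the monodromy groups of the indecomposable polynomials
in $k[X]\setminus k[X^p]$ whose degree exceeds an absolute constant.
If the group is affine, then its point stabilizer is cyclic, is dihedral,
or lies between $\GL_m(q)$ and $\GammaL_m(q)$. Otherwise its socle
belongs to one of seven families, and every large member of these families
occurs. As a consequence we determine the nonabelian composition factors
of the monodromy groups of polynomials over $k$, apart from a finite set
of simple groups which does not depend on $p$.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p\ge 0$, and let
$f\in k[X]$ have degree $n>1$ and nonzero derivative. The
\emph{monodromy group} of $f$ is the Galois group $G$ of $f(X)-u$ over
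$k(u)$, where $u$ is transcendental over $k$. We view it as a permutation
group on the roots. This group governs the decompositions of $f$ and the
factorization of $f(X)-f(Y)$, and it is the starting point for studying the
values of $f$ over finite fields. Every such $f$ is a composition of
indecomposable polynomials, and $f$ is indecomposable exactly when $G$ is
primitive. So the basic question is which primitive groups arise.

For $p=0$ the answer is due to Feit \cite{Fe} and M\"uller \cite{Mu}:
if $n>31$ then $G$ is cyclic, dihedral, alternating or symmetric. For $p>0$
there are many more examples. Abhyankar \cite{Ab2,Ab4} and Abhyankar and
Inglis \cite{AI} constructed polynomials with various classical groups as
monodromy groups. Guralnick and Zieve \cite{GZ} determined the
polynomials of degree $q(q-1)/2$ with socle $\PSL_2(q)$, under a
ramification hypothesis. They also posed the problem of classifying all
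indecomposable polynomials whose group is neither alternating nor symmetric.

The main general restrictions on $G$ are those of Guralnick and Saxl
\cite{GS}, which come from the transitivity of an inertia group at infinity.
This condition alone admits three large classes of groups:
\begin{enumerate}
\item[(1)] all primitive affine groups of degree $p^e$;
\item[(2)] the groups $\PGL_m(r)$ on projective space, for every prime
power $r$;
\item[(3)] groups of $p$-power degree in product action, with any number of
factors.
\end{enumerate}
We settle all three classes, and so obtain the analogue of the theorem of
Feit and M\"uller in every characteristic.

\begin{thm}
\label{main}
There is an absolute constant $N$ with the following property. Let $k$ be
algebraically closed of characteristic $p>0$, and let
$f\in k[X]\setminus k[X^p]$ be indecomposable of degree $n>N$. Then the
monodromy group $G$ of $f$ satisfies one of the following, where $q$ denotes
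a power of $p$:
\begin{enumerate}
\item $n\ne p$ is prime, and $G$ is cyclic or dihedral;
\item $n=p^e$ and $G=\F_p^e\rtimes G_0$, where either $G_0$ is cyclic or
dihedral, or\/ $\GL_m(q)\le G_0\le\GammaL_m(q)$ with $q^m=n$ and $m\ge2$;
\item the socle of $G$ and its action are listed in Table~A.
\end{enumerate}
Conversely, every entry of Table~A with $n>N$ occurs for some indecomposable
polynomial over $k$, and so does $G=\AGL_m(q)$ whenever $q^m>N$.
\end{thm}

\begin{center}
\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{cllll}
&socle&action on&$n$&conditions\\
\hline
1&$A_n$&points&any&\\
2&$\PSL_m(q)$&$1$-spaces&$\frac{q^m-1}{q-1}$&$m\ge2$\\
3&$A_q$&$2$-subsets&$\frac{q(q-1)}2$&\\
4&$\Omega_{2m+1}(q)$&hyperplanes of minus type&$\frac{q^m(q^m-1)}2$&$m\ge1$\\
5&$\POmega^+_{2m}(q)$&an orbit of nonsingular $1$-spaces&
  $\frac{q^{m-1}(q^m-1)}{\gcd(2,q-1)}$&$m\ge2$\\
6&$\PSU_{2m}(q)$&nonsingular $1$-spaces&$\frac{q^{2m-1}(q^{2m}-1)}{q+1}$&$m\ge2$\\
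7&$A_\ell\times A_\ell$&$\{1,\dots,\ell\}^2$&$\ell^2$&$p>2$, $\ell\in\{q,2q\}$
\end{tabular}

\smallskip
Table~A
\end{center}

For even $q$, row 4 is the action of $\Sp_{2m}(q)$ on the cosets of
$\mathrm O^-_{2m}(q)$. Row 4 with $m=1$ is the subject of \cite{GZ}. Row 5
with $m=2$ is the diagonal action of $\PSL_2(q)\times\PSL_2(q)$.
Powers and Chebyshev polynomials give the groups in (i). In (ii), cyclic
groups $G_0$ come from additive and subadditive polynomials, and dihedral
examples were found by Guralnick and M\"uller \cite{GM}.

Thus only finitely many groups in class (2) occur with $p\nmid r$. In class
(3), a group of large degree must have exactly two factors, both alternating,
and $p$ must be odd. We know of no earlier examples for row 7. One of ours is
\begin{equation}
\label{example}
R\cdot\bigl(R^{(q-1)/2}+X\bigr)^2,\qquad R=-2X^q-X^2-4,
\end{equation}
which has degree $q^2$ and monodromy group $S_q\wr S_2$.

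The monodromy group of $g\circ h$ maps onto that of $g$, and the kernel is a
subdirect product of normal subgroups of the monodromy group of $h$. So
Theorem~\ref{main} also applies to decomposable polynomials, as follows.

\begin{cor}
There is a finite set $\mathcal E$ of simple groups such that the following
holds for every algebraically closed field $k$ of characteristic $p>0$.
A nonabelian finite simple group outside $\mathcal E$ is a composition factor
of the monodromy group of some $f\in k[X]\setminus k[X^p]$ if and only if it is
alternating or is one of
\[\PSL_m(q),\qquad \PSU_{2m}(q),\qquad \Omega_{2m+1}(q),\qquad\POmega^+_{2m}(q)\]
with $q$ a power of $p$.
\end{cor}

We do not compute $N$, and we do not list the individual polynomials
belonging to each group. Note that for $p>N$ the polynomials of degree at
most $N$ are tamely ramified, so their groups are on the list of Feit and
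M\"uller.

We now describe the proof and what it owes to earlier work. The reduction to
classes (1)--(3) follows the approach of \cite{GS}, and rests on the
classification of finite simple groups. We then use the fact that the source
of $f$ has genus zero. This says that the constituents of the permutation
character do not occur in the Tate module of the Galois closure, a point of
view developed in \cite{Gu2}. Comparisons between different actions of $G$
are a standard tool in characteristic zero \cite{GSh,NZ}. Our method is to
arrange such comparisons as nonnegative class functions which vanish at the
identity. The unknown higher ramification groups then contribute with a
known sign, and can be discarded. This handles class (3).

Class (1) was recently treated for exceptional polynomials by Fan \cite{Fan}
and Y.~Li \cite{Li}. Our short argument for it adapts that of \cite{Li},
where the equality of orbits on the dual space and the use of McConnel's
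theorem appear. For class (2) we use the wild form of Scott's inequality
\cite{Sc}. The existence of the almost simple groups in Table~A is
essentially due to Abhyankar and Inglis \cite{Ab1,Ab2,Ab4,AI}. Since we need
all $m$ and $q$, as well as the diagonal case, we give a uniform construction.

Section~2 contains the group-theoretic reduction. In Section~3 we treat the
three classes, which proves the first half of Theorem~\ref{main}. In
Section~4 we construct the polynomials. The results we quote about finite
groups are stated in an appendix.

\textbf{Notation:} From now on $p>0$. We write $\Omega$ for the set of roots
of $f(X)-u$, and $E$ for the splitting field. For $b\in k\cup\{\infty\}$, the
ramification groups (in the lower numbering) of a place of $E$ over $u=b$ are
$I_0(b)\ge I_1(b)\ge\cdots$. We put $I=I_0(\infty)$ and $P=I_1(\infty)$.
A group is \emph{cyclic mod $p$} if it has a normal Sylow $p$-subgroup with a
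cyclic complement. Every $I_0(b)$ is cyclic mod $p$, and $I$ is transitive on
$\Omega$. The average of a function $\Psi$ over a group $H$ is $\av\Psi H$.
For a prime $s$, the $s$-part of $n$ is $n_s$, and $n_{s'}=n/n_s$.
\emph{Large} means larger than some absolute constant, and all implied
constants are absolute.

\section{Group theory}

In this section we use only the existence of the subgroup $I$. Results of
this kind go back to \cite{GS}. We derive the form we need from the theorem
of C.~H.~Li and Xia \cite{LX}.

\begin{thm}
\label{groups}
Let $G$ be a primitive group of large degree $n$, with a transitive subgroup
$I$ which is cyclic mod $p$. Then one of the following holds:
\begin{enumerate}
\item the socle of $G$ and its action are in rows 1--6 of Table~A;
\item $G$ is affine, and either $n$ is a power of $p$, or $n\ne p$ is prime and
$I\unlhd G$;
\item $\PSL_m(r)\le G\le\PGammaL_m(r)$ acting on $1$-spaces, where $p\nmid r$;
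\item $G\le K\wr S_t$ acts on $\Delta^t$ as in Theorem~\ref{onan}\emph{(iv)},
where $\ell:=|\Delta|$ is a power of $p$, or $t=2$ and $\ell$ is twice a power
of $p$.
\end{enumerate}
\end{thm}

We begin with two lemmas.

\begin{lemma}
\label{cycles}
Suppose that $G$ acts on $\Delta^j$, and that the kernel of some homomorphism
$G\to S_t$ acts coordinatewise. Then $|\Delta|_s^{\,j-1}\le t$ for every prime
$s\ne p$.
\end{lemma}

\begin{proof}
The Sylow $p$-subgroup of $I$ has $n_{p'}$ orbits, and a cyclic complement
permutes them transitively. Let $\sigma$ be the $s$-part of a generator of the
complement. Then every cycle of $\sigma$ has length at least
$n_s=|\Delta|_s^{\,j}$. On the other hand, $\sigma^a$ acts coordinatewise for
some $1\le a\le t$. Any $s$-element of $\Sym(\Delta)$ has a cycle of length
dividing $|\Delta|_s$. So $\sigma$ has a cycle of length at most
$t|\Delta|_s$.
\end{proof}

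\begin{lemma}
\label{psl2}
In Theorem~\ref{lx}\emph{(b)}, if $r>5$ and $A$ is cyclic mod $p$, then
$p\mid r$.
\end{lemma}

\begin{proof}
The subgroup $U$ of order $r$ is normal in $A$ and self-centralizing in
$\Aut(L)$. If $p\nmid r$, then the Sylow $p$-subgroup of $A$ centralizes $U$
and so is trivial. Then $A$ is cyclic, so $A=U$. This gives
$|L|\le 2r(r+1)$, which is false.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{groups}]
We go through the cases of Theorem~\ref{onan}.
If $G$ is affine and $p\nmid n$, then $I$ is generated by an $n$-cycle. An
affine group of degree $n>4$ contains an $n$-cycle only if $n$ is prime, so
(ii) holds.

If $G$ preserves a product structure $\Delta^t$, then Lemma~\ref{cycles} shows
that $|\Delta|$ is as in (iv). The order of a nonabelian simple group has at
least three prime factors, so $|\Delta|$ is not a power of such an order.
Hence (iv) holds.

Suppose $G$ has diagonal type with socle $L^t$. Some prime $s\ne p$ has
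$|L|_s\ge4$, and Lemma~\ref{cycles} gives $4^{t-2}\le t$. So $t=2$. Let $A$
and $B$ be the two projections of $I':=I\cap\Aut(L)^2$. If $I'\ne I$ then
$A\cong B$, so $|I'|_{p'}=|A|_{p'}$. Then $\Aut(L)$ has an element of order at
least $|L|_{p'}/2$, contrary to Theorem~\ref{orders}. Thus $I'=I$, and
transitivity gives $L\subseteq AB$. As $AL=BL$, the almost simple group $AL$
equals $AB$. By Theorem~\ref{lx}(b) and Lemma~\ref{psl2}, $L=\PSL_2(q)$ with
$q$ a power of $p$. This is row 5 with $m=2$.

Finally let $G$ be almost simple. By Theorem~\ref{lx}(a), it is as in one of
rows 1--6 with $q$ replaced by a power $r=s^e$ of some prime $s$. We must
show that $s=p$ in rows 3--6, so suppose $s\ne p$. In row 3 the group $I$ is
primitive on $r$ points, so it has no nontrivial normal $p$-subgroup. It is
then cyclic, and cannot be transitive on $2$-subsets. Row 4 with $m=1$ is
excluded by Lemma~\ref{psl2}. In the other cases $I$ has an element of order
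$n_s\ge r^{\max(2,m-1)}/2$. A unipotent element of $L$ has order at most
$s(2m+1)$, and $|\Aut(L)\col L|_s\le6e$. Since $es\le r$, we get
$r^{\max(1,m-2)}\le36m$, which bounds $n$.
\end{proof}

\section{Consequences of genus zero}

In this section $G$ is the monodromy group of a polynomial $f$, and we analyze
cases (ii)--(iv) of Theorem~\ref{groups}. Call a class function on $G$
\emph{special} if it is a linear combination of irreducible constituents of
the permutation character on $\Omega$. For a class function $\Psi$ with
$\Psi(1)=0$, put
\[c_b(\Psi)=\sum_{j\ge0}\frac{\av\Psi{I_j(b)}}{|I_0(b)\col I_j(b)|}.\]
This is the negative of the Artin conductor of $\Psi$ at $b$. In particular it
is an integer when $\Psi$ is a virtual character \cite[Ch.~VI]{Se}. Each
$\Psi$ we use is either real-valued or a virtual character, so its averages
over subgroups are real.

\begin{lemma}
\label{key}
Let $\Psi$ be the sum of a character (possibly zero) and a special function,
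and suppose $\Psi(1)=0$. Then $\sum_b c_b(\Psi)\le2\av\Psi G$. If moreover
$\operatorname{Re}\Psi\ge0$, then for every $b$ we have
\[0\le\av\Psi{I_0(b)}\le c_b(\Psi)\le2\av\Psi G.\]
\end{lemma}

\begin{proof}
Let $\Theta$ be the character of $G$ on a Tate module of the Jacobian of $E$,
at a prime other than $p$. Write $a_b$ for the Artin conductor at $b$. By
Weil's formula \cite[Ch.~VI, \S4]{Se}, every class function $\chi$ satisfies
\[(\chi,\Theta)=2\av\chi G-2\chi(1)+\sum_b a_b(\chi).\]
For a transitive permutation character this is twice the genus of the
corresponding subfield of $E$. A root of $f(X)-u$ generates a field of genus
zero, so $\Theta$ is orthogonal to every special function. Therefore
$2\av\Psi G-\sum_bc_b(\Psi)=(\Psi,\Theta)\ge0$. If $\operatorname{Re}\Psi\ge0$
then each term in each $c_b(\Psi)$ is nonnegative.
\end{proof}

\subsection{The affine case}

\begin{lemma}
\label{dihedral}
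Let $f$ be any polynomial of degree $n>1$ prime to $p$. If $I\unlhd G$ then
$G$ is cyclic or dihedral.
\end{lemma}

\begin{proof}
Here $I$ is cyclic and regular, and hence self-centralizing. It is the inertia
group of each of the $|G\col I|$ infinite places $\mathfrak p$ of $E$, and a
root $x\in\Omega$ has a simple pole at each of them. The value of
$\sigma(x)/x$ at $\mathfrak p$ defines a faithful character
$\theta_{\mathfrak p}$ of $I$. These characters are permuted by conjugation,
so they are distinct. Thus
$\sum_{\sigma\in I}\theta_{\mathfrak p}(\sigma)^{-1}\sigma(x)$ has a simple
pole at $\mathfrak p$ and no other pole. So $E$ is rational and
$G\le\PGL_2(k)$. Now $I$ fixes at most two places, and an element which
interchanges them inverts $I$.
\end{proof}

\begin{prop}
\label{affine}
In case \emph{(ii)} of Theorem~\ref{groups}, the group $G$ satisfies
\emph{(i)} or \emph{(ii)} of Theorem~\ref{main}.
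\end{prop}

\begin{proof}
By Lemma~\ref{dihedral} we may assume that $G=V\rtimes G_0$ with $V=\F_p^e$
and $G_0\ne1$. Then $P$ is transitive. Let $O$ be an orbit of $G_0$ on the
nonzero elements of the dual $V^*$, and let $\pi$ be its permutation
character. The module $\mathbb C[\Omega]$ is a sum of $V$-eigenlines indexed
by $V^*$. Those indexed by $O$ span a $G$-module, whose character $\rho$ is
special and satisfies $|\rho|\le\pi$.

Apply Lemma~\ref{key} to $\Psi=\pi-\rho$. The average of $\rho$ over a
transitive subgroup is zero. So $\av\Psi G=1$ and $\av\Psi P>0$, and
$\av\Psi I$ is the number of $I$-orbits on $O$. Since
$\av\Psi I<c_\infty(\Psi)\le2$ and both numbers are integers, $I$ is
transitive on $O$ and equality holds in Lemma~\ref{key}. Equality means that
the subfield corresponding to $O$ has genus zero. Thus $G_0$, acting
faithfully on $O$, is the monodromy group of a polynomial. (These facts are
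contained in \cite[Thm.~4.1]{Li}.)

The image $C$ of $I$ in $G_0$ has the same orbits on $V^*$ as $G_0$, so it is
irreducible. Hence it has no nontrivial normal $p$-subgroup, and it is
cyclic. We may identify $V^*$ with $\F_n$ so that $C\le\F_n^*$. By
Theorem~\ref{linear}, either $\GL_m(q)\le G_0\le\GammaL_m(q)$ with $m\ge2$, or
$G_0\le\GammaL_1(n)$. In the second case $C\unlhd G_0$, and
Lemma~\ref{dihedral} applies to the polynomial attached to $O$.
\end{proof}

\subsection{The linear case}

\begin{prop}
\label{cross}
Case \emph{(iii)} of Theorem~\ref{groups} does not occur for large $n$.
\end{prop}

Write $r=s^e$ with $s\ne p$ prime. Put $V=\F_r^m$ and $M=\End_{\F_r}(V)$. Then
$M$ is a faithful $\F_sG$-module of dimension $D=em^2\le4(\log_2n)^2$. Call a
quantity \emph{negligible} if it is $O(n^{-c})$ for an absolute constant
$c>0$, and write $\epsilon$ for any such quantity. Let $g_E$ be the genus of
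$E$, and put $\delta=(2g_E-2)/|G|$. For large $n$ the group $G$ is nonsolvable
and does not embed in $\PGL_2(k)$, so $\delta>0$. We will show first that
$\delta$ is not negligible, and then that it is.

By Theorem~\ref{linear}(c), we may identify $V$ with a field $F$ of order $r^m$
so that the preimage of $I$ lies in $\GammaL_1(F)$. The $\F_r$-linear elements
of this preimage which lie in $F^*$ form a subgroup of index at most $me^2$ in
$F^*$. They therefore generate the ring $F$, so that
$\F_r\subseteq F\subseteq M$. Let $S=I\cap(F^*/\F_r^*)$ and $\mu=|I\col S|$.
Then $S$ is cyclic and normal in $I$, and $\mu\le me'$, where
$e'=|G\col G\cap\PGL_m(r)|$.

\begin{lemma}
\label{infinity}
The jumps in the upper ramification filtration of $I$ lie in
$\frac1\mu\mathbb Z$ and are less than $2$. If $|P|>4\mu^3$, then $|P|=p$ and
$P\le S$.
\end{lemma}

\begin{proof}
Each jump is the Swan conductor of an irreducible character of $I$ divided by
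its degree, and these degrees divide $\mu$. Let $v$ be the largest jump. A
nontrivial normal subgroup of $I$ has at most $n/2$ orbits on $\Omega$. So the
different exponent of $f$ at infinity is at least $n-1+vn/2$, and
Riemann--Hurwitz gives $v<2$.

A totally ramified cyclic extension of degree $p^a>1$ in characteristic $p$
has an upper jump which is at least $p^{a-1}$ \cite{Sch}. Passing from $S$ to
$I$ divides an upper jump by at most $\mu$. Hence $|P\cap S|<2p\mu$. If
$p\le2\mu$ then $|P|\le4\mu^3$. Otherwise $P\le S$ and $|P|<p^2$.
\end{proof}

\begin{lemma}
\label{gap}
The number $\delta$ is not negligible.
\end{lemma}

\begin{proof}
Put $w_b=\sum_{j\ge1}(|I_j(b)|-1)/|I_0(b)|$ and $d_b=1-1/|I_0(b)|+w_b$. If
$\delta$ is negligible, then so is the positive number
\[\eta:=\delta+\frac1{|I|}=w_\infty-1+\sum_{b\ne\infty}d_b.\]
At a wild branch point the Swan conductor of $M$ is a positive integer. So the
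largest upper jump there is at least $1/D$, and $w_b\ge1/(2D)$. Since
$w_b|I_0(b)|$ is a positive integer, it follows that either $d_b=1$ or
$d_b\ge1+1/(4D)$. At a tame branch point $d_b$ is $1/2$ or at least $2/3$.
Hence $\sum_{b\ne\infty}d_b\ge1$ would force $\eta\ge1/(4D)$.

So there is at most one finite branch point, and it is tame. Thus
$\eta=w_\infty-1/a$ for some integer $a\ge1$. If a fraction with denominator
$B$ exceeds $1/a$, then it does so by at least $1/(2B^2)$; to see this,
separate the cases $a\ge2B$ and $a<2B$. By Lemma~\ref{infinity}, the number
$w_\infty=\int_0^\infty(1-1/|I^v|)\,dv$ has denominator dividing $\mu|P|$. If
$|P|\le8\mu^3$, this gives $\eta\ge1/(128\mu^8)$. Otherwise $|P|=p$ and
$w_\infty=v-v/p$ with $v\in\frac1\mu\mathbb Z$ and $v<2$. Then
$\eta\ge1/(2\mu^2)-2/p\ge1/(4\mu^2)$. As $\mu\le D$, both bounds are
contradictions.
\end{proof}

For $H\le G$, let $\omega(H)$ be the number of $H$-orbits on $\Omega$ divided
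by $n$, and put $\alpha(H)=(\dim M^H)/D$. Set $\omega^*(H)=\omega(H)-1/|H|$
and $\alpha^*(H)=\alpha(H)-1/|H|$. Call an element of $\PGL_m(r)$ \emph{small}
if a preimage has an eigenspace on $V$ of codimension less than $m/100$.

An element outside $\PGL_m(r)$ fixes at most $2\sqrt n$ points of $\Omega$. An
element of $\PGL_m(r)$ which is not small fixes at most $mr^{-m/100}n$ points.
A small element other than the identity fixes at most $(\frac12+\epsilon)n$
points. So if $H$ has $\nu$ small elements, then
\begin{equation}
\label{omega}
\omega^*(H)\le\frac{\nu-1}{2|H|}+\epsilon.
\end{equation}

\begin{lemma}
\label{compare}
If $H\le G$ is cyclic mod $p$, then $\alpha^*(H)\ge0$ and
$\omega^*(H)\le\frac23\alpha^*(H)+\epsilon$.
\end{lemma}

\begin{proof}
By \eqref{omega} it suffices to show that $|H|\alpha(H)\ge\max(1,0.88\nu)$. By
Galois descent, $|H|\alpha(H)$ is unchanged when $H$ is replaced by
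$H\cap\PGL_m(r)$. So assume $H\le\PGL_m(r)$. Write $H=H'\rtimes R$, where $R$ is
a cyclic $s$-group and $s\nmid|H'|$.

Powers of small elements are small. So the small elements of $R$ form a
subgroup $R_1$, and all small elements of $H$ lie in $H'R_1$. A cyclic
$s$-group of order $a$ acting on an $\F_s$-space fixes at least $1/a$ of its
dimension. Hence $|H|\alpha(H)\ge|H'R_1|\alpha(H'R_1)\ge|H'|\alpha(H')$. The
last number is at least $1$, because $\alpha(H')=\av{|\beta|^2}{H'}/m^2$ for
the Brauer character $\beta$ of $V$. We may also assume that $R=R_1$.

Lift a generator of $R$ to a unipotent matrix $\gamma$, and extend scalars to
an algebraic closure of $\F_r$. Decompose $V$ into homogeneous components for
the preimage of $H'$. A component which is stable under $\gamma$ has the form
$U\otimes U'$. Here $U$ is an extension of an irreducible module for that
preimage, and $U'$ is an $R$-module. Let $V^\circ$ be the sum of the spaces
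$U\otimes (U')^\gamma$.

Each Jordan block of $U'$ embeds in the regular $R$-module, so
$\dim(U\otimes U')^\gamma\le\dim U\cdot\dim (U')^\gamma$. On the sum of the
components which are not stable, $\gamma$ fixes at most half of the dimension.
Therefore $0.99m\le\dim V^\gamma\le(m+\dim V^\circ)/2$, so that
$\dim V^\circ\ge0.98m$. If $\beta^\circ$ is the Brauer character of $V^\circ$,
then
\[m^2\alpha(H)\ge\sum\dim\End_R(U')\ge\sum\bigl(\dim (U')^\gamma\bigr)^2
 =\av{|\beta^\circ|^2}{H'}.\]
Some coset of $H'$ contains at least $\nu/|R|$ small elements. Dividing by one
of them, we find at least $\nu/|R|$ elements of $H'$ with an eigenspace of
codimension less than $0.02m$. Each of these has $|\beta^\circ|\ge0.94m$.
Hence $|H|\alpha(H)\ge0.88\nu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cross}]
For a function $\phi$ on subgroups, let $\sum^*\phi$ be the sum of
$\phi(I_j(b))/|I_0(b)\col I_j(b)|$ over all $b$ and $j$ with $I_j(b)\ne1$. The
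Riemann--Hurwitz formulas for $f$ and for $E$ give
\[\Sum(1-\omega)=2-\frac2n\qquad\text{and}\qquad\delta=\Sum\omega^*-\frac2n.\]
By \eqref{omega} we have $1-\omega(H)\ge1/5$ for $H\ne1$, so $\sum^*1\le10$.
If $m\le100$ then only the identity is small, so $\delta$ is negligible,
contrary to Lemma~\ref{gap}. Assume now that $m>100$.

The module $M$ is self-dual, and $\dim M^G=e/e'$. The
Grothendieck--Ogg--Shafarevich formula \cite[Thm.~V.2.12]{Mi} says that the
direct image on $\mathbb P^1$ of the sheaf defined by $M$ has Euler
characteristic $2D-D\sum^*(1-\alpha)$. This is at most the sum $2e/e'$ of the
dimensions of $H^0$ and $H^2$. In other words,
\begin{equation}
\label{scott}
\Sum\alpha^*\le\delta+\frac2{e'm^2}.
\end{equation}

We claim that the terms with $b=\infty$ contribute at least
$2/(e'm^2)-\epsilon$. Since $F\subseteq M$, we have $\alpha(S)\ge1/m$ and
$\alpha(I)\ge1/(m\mu)$. This proves the claim if $\mu=1$. Suppose $\mu>1$. The
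$p'$-part of $S$ commutes with $P$ and lies in a cyclic complement to $P$, so it
is central in $I$. A nontrivial automorphism of $F$ fixes at most $r^{m/2}$
elements of $F^*/\F_r^*$. Hence $|P|\ge n/(\mu r^{m/2})\ge n^{1/3}$. By
Lemma~\ref{infinity}, $P$ has order $p$ and lies in $S$, and its upper jump is
at least $1/\mu$. So the contribution is at least
\[\alpha^*(I)+\frac{\alpha^*(P)}\mu\ge\frac2{m\mu}-\epsilon
  \ge\frac2{e'm^2}-\epsilon,\]
as claimed.

Thus the finite branch points contribute at most $\delta+\epsilon$ to
\eqref{scott}. The identity is the only small element of $I$, so the terms of
$\sum^*\omega^*$ with $b=\infty$ are negligible. Lemma~\ref{compare} now gives
$\delta\le\frac23\delta+\epsilon$. This again contradicts Lemma~\ref{gap}.
\end{proof}

\subsection{The product case}

\begin{prop}
\label{product}
In case \emph{(iv)} of Theorem~\ref{groups}, if $n$ is large then $t=2$, $p$ is
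odd, and $K\ge A_\ell$.
\end{prop}

Write $\Omega=\Delta_1\times\dots\times\Delta_t$, so that $G$ also acts on the
disjoint union of the $\Delta_i$. Let $G_1$ be the stabilizer of $\Delta_1$,
and let $B$ be the subgroup which stabilizes every $\Delta_i$. Let
$E_1\subset E_2$ be the fixed fields of $G_1$ and of the stabilizer of a point
of $\Delta_1$.

The permutation characters belonging to $E_2$ and $E_1$ differ by a summand of
the permutation character on $\Omega$ with no trivial constituent. This
summand is special and has no $I$-invariants. So $E_1$ and $E_2$ have the same
genus, and every infinite place of $E_1$ is totally ramified in $E_2$. By
Riemann--Hurwitz, both genera are zero. Since $p\mid\ell$, each of these places
contributes at least $\ell$ to a different of degree $2\ell-2$, so there is only
one. Hence $E_1=k(z)$ and $E_2=k(y)$, where
\[u=g(z),\qquad z=h(y)\]
for polynomials $g$ and $h$ of degrees $t$ and $\ell$. The monodromy group of
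$h$ is $K$, and $I$ permutes the $\Delta_i$ transitively.

For $\sigma\in G$, let $F_i(\sigma)$ be the number of points of $\Delta_i$ fixed
by $\sigma$; this is zero if $\sigma$ moves $\Delta_i$. Then $\sum_iF_i^a$ is a
permutation character for each $a\ge1$. Let $N_d(\sigma)$ be the number of
$x\in\Omega$ for which $x$ and $\sigma x$ differ in exactly $d$ coordinates.
This is the trace of the product of $\sigma$ with a $G$-endomorphism of
$\mathbb C[\Omega]$, so $N_d$ is special. Its average over any transitive
subgroup is $\binom td(\ell-1)^d$. We have
\begin{equation}
\label{counts}
\begin{aligned}
&N_0=\prod_iF_i\quad\text{and}\quad N_1=\sum_i(\ell-F_i)\prod_{j\ne i}F_j
  &&\text{on $B$},\\
&N_2\ge(\ell-1)N_0&&\text{off $B$}.
\end{aligned}
\end{equation}
For the last inequality, suppose $\sigma$ moves $\Delta_i$, and change the
$i$-th coordinate of a fixed point $x$ to obtain $x'$. Then $x'$ and
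$\sigma x'$ differ in two coordinates, and together they determine $x$.

\begin{lemma}
If $n$ is large, then $\ell$ is large and $K\ge A_\ell$.
\end{lemma}

\begin{proof}
Let $\pi$ be the permutation character on the cosets of the kernel of
$G_1\to K$. By \eqref{counts}, $N_0\le\ell N_1+N_2$ away from the identity. So
\[\Psi=\pi-t|K|\ell^{-t}(N_0-\ell N_1-N_2)\]
is nonnegative and vanishes at $1$. Lemma~\ref{key} gives
\[\av\pi I-1=\av\Psi I-\av\Psi G\le\av\Psi G\le1+t^3|K|\ell^{2-t}.\]
Now $\av\pi I$ is the index in $K$ of the image of $I\cap G_1$. This image is
solvable and $K$ is not, so $\av\pi I\ge5$. Thus $t$ is bounded in terms of
$\ell$, and so $\ell$ is large. Apply Theorem~\ref{groups} and
Proposition~\ref{cross} to $h$. Among rows 1--6, only row 1 allows a large
degree of the form $p^a$ or $2p^a$.
\end{proof}

We will use the following remark twice. A primitive group of degree $a$ which
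is cyclic mod $p$ is a subgroup of $\AGL_1(a)$. This is clear if the group is
cyclic. Otherwise the center of the Sylow $p$-subgroup is regular and
self-centralizing, and a cyclic complement acts irreducibly on it.

\begin{lemma}
If $n$ is large then $t\le3$.
\end{lemma}

\begin{proof}
Suppose $t\ge4$, and put
\[\Psi=\sum_iF_i^3-t\ell^{3-t}\Bigl(N_0-\frac{N_2}{\ell-1}\Bigr).\]
Then $\Psi(1)=0$. Also $\Psi\ge0$, by \eqref{counts} and the inequality of
arithmetic and geometric means. Since $K$ has five orbits on $\Delta_1^3$, we
have $\av\Psi G\le5+t^3\ell^{4-t}/2\le37$. As in the previous proof, it follows
that $I\cap G_1$ has at most $42$ orbits on $\Delta_1^3$.

Take a maximal chain of block systems for $I\cap G_1$ on $\Delta_1$. It has at
most $42$ steps, since different steps give different orbits on pairs. The
primitive group induced at a step of degree $a$ has order less than $a^2$, so
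it has more than $a$ orbits on triples. Thus $a\le42$ at every step, and
$\ell$ is bounded.
\end{proof}

\begin{lemma}
If $n$ is large then $t\ne3$.
\end{lemma}

\begin{proof}
Suppose $t=3$. Then $\ell$ is a power of $p$, so $P$ is transitive on $\Omega$.

\emph{Step 1: the finite branch points.} The function
\[\Psi_1=\sum_iF_i^2-\frac3\ell\Bigl(N_0-\frac{N_2}{\ell-1}\Bigr)\]
vanishes at $1$. It is at least $\frac12\sum_{i<j}(F_i-F_j)^2$ on $B$, and at
least $\sum_iF_i^2$ off $B$. Let $J=I_0(b)$ for a finite branch point $b$, and
put $J'=J\cap B$. By Lemma~\ref{key},
\begin{equation}
\label{bounds}
\av{\Psi_1}J\le22\qquad\text{and}\qquad\av{N_1}J\le c_b(N_1)\le6(\ell-1).
\end{equation}
Let $o_i$ be the number of orbits of $J'$ on $\Delta_i$. The first bound shows
that $o_i-o_j=O(1)$. The second shows:
\begin{equation}
\label{trivial}
\text{if $J'$ fixes at least $\ell/4$ points of each $\Delta_i$, then $J'=1$,}
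\end{equation}
because in that case $\av{N_1}{J'}\ge(\ell/4)^2\sum_i(\ell-o_i)$.

We claim that $J$ permutes the $\Delta_i$ transitively. Suppose instead that it
stabilizes $\Delta_3$. The finite part of the different of $h$ has degree less
than $\ell$. If $J=J'$, this gives $\sum_i(\ell-o_i)<\ell$. If $J\ne J'$, then
$J$ has $o_3/2+O(1)$ orbits on $\Delta_3$, because $F_3^2\le\Psi_1$ off $B$. In
that case $(\ell-o_1)+(\ell-o_3/2)\le\ell+O(1)$. Either way
$o_i\ge2\ell/3-O(1)$ for all $i$. Since $J'$ fixes at least $2o_i-\ell$ points
of $\Delta_i$, we get $J'=1$ from \eqref{trivial}. So $J$ is generated by an
involution $\sigma$ which interchanges $\Delta_1$ and $\Delta_2$, and
$F_3(\sigma)=O(1)$. But then $N_1(\sigma)\ge\ell(\ell-F_3(\sigma))$, which
contradicts \eqref{bounds}.

Thus $g$ is totally ramified over every finite branch point of $f$. After
linear changes of variable, there are two possibilities. Either $p\ne3$,
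$g=X^3$, and $0$ is the only finite branch point of $f$; or $p=3$, $g=X^3-X$,
and $f$ has no finite branch point. In both cases $|G\col B|=3$.

\emph{Step 2: the inertia group at infinity.} Let $\chi_i$ be the character
$F_i-1$ of $B$, and put
\[\Psi_2=\operatorname{Ind}_B^G(\chi_1^2)-\operatorname{Ind}_B^G(\chi_1\chi_2).\]
This equals $\frac12\sum_{i<j}(F_i-F_j)^2$ on $B$, and vanishes off $B$. The
second induced character is a summand of the permutation character on $\Omega$,
and has no invariants under $P$. So $\av{\Psi_2}G=1$ and $\av{\Psi_2}P>0$.
Also $\av{\Psi_2}I+1$ is the rank of $I\cap B$ on $\Delta_1$. By
Lemma~\ref{key} and integrality,
\[\av{\Psi_2}I=1,\qquad c_\infty(\Psi_2)=2,\qquad
  c_b(\Psi_2)=0\quad\text{for $b\ne\infty$}.\]
Hence $I\cap B$ is doubly transitive on each $\Delta_i$, and so acts there as
$\AGL_1(\ell)$. Moreover $F_1=F_2=F_3$ on every finite inertia group.

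Double transitivity implies that the difference of two roots of $h(X)-z$ has the
same valuation at all infinite places of $E$. If $h$ had no finite branch
point, such a difference would have no finite zeros or poles, and so would be
constant. Then $K$ would be abelian. So $h$ has a finite branch point. Thus
$p\ne3$, and $J=I_0(0)$ satisfies $J'\ne1$.

\emph{Step 3: the contradiction.} Put $\Psi_3=\sum_iF_i^3-3N_0$. This is
nonnegative on $B$ and equals $-3N_0$ off $B$. Also $\Psi_3(1)=0$ and
$\av{\Psi_3}G=2$. All wild inertia groups lie in $B$, and
$|I\col P|\le3(\ell-1)$. The group $\AGL_1(\ell)$ has $\ell+2$ orbits on
$\Delta_1^3$, and its translation subgroup has $\ell^2$. So
\[c_\infty(\Psi_3)\ge\av{\Psi_3}I+\frac{\av{\Psi_3}P}{|I\col P|}
 \ge(\ell-1)+\frac{3\ell^2-3}{3(\ell-1)}=2\ell.\]
By Lemma~\ref{key}, $\av{\Psi_3}J\le c_0(\Psi_3)\le4-2\ell$. Therefore the
average of $N_0$ over $J\setminus B$ is at least $\ell-2$.

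Let $P_0=I_1(0)$. If $J$ is cyclic, let $\gamma$ generate $J$; otherwise let
$\gamma$ generate a complement to $P_0$. In the second case, each element of
$P_0\gamma^j$ has a power which is conjugate to $\gamma^j$. So in both cases
the average of $N_0(\gamma^j)=F_1(\gamma^{3j})$ over the $j$ prime to $3$ is at
least $\ell-2$. A point moved by $\gamma^3$ is fixed by $\gamma^{3j}$ for at
most half of these $j$. Hence $\gamma^3$ moves at most four points of each
$\Delta_i$. If $J$ were cyclic, \eqref{trivial} would give $J'=1$. So $J$ is
not cyclic, which forces $|P_0|\ge3$. Also $|J'\col P_0|\le4$.

Let $J'_j=I_j(0)\cap B$. The part of the different of $h$ over $z=0$ has degree
\begin{equation}
\label{last}
\frac1{|J'|}\sum_{j\ge0}\ \sum_{1\ne\sigma\in J'_j}\bigl(\ell-F_1(\sigma)\bigr).
\end{equation}
The terms $\ell$ contribute at least
$\ell\bigl(1+(|P_0|-2)/|J'|\bigr)\ge13\ell/12$. On $J'\setminus\{1\}$ we have
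$N_1=3F_1^2(\ell-F_1)\ge3(\ell-1)F_1$. So by \eqref{bounds} the terms
$F_1(\sigma)$ contribute at most $6$. Thus \eqref{last} exceeds $\ell$, which is
impossible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{product}]
It remains to exclude $t=p=2$. In this case the two roots of $g(X)-u$ differ by
a nonzero constant. A root $x\in\Omega$ corresponds to a pair of conjugates
$y_1,y_2$ of $y$ for which $h(y_1)$ and $h(y_2)$ are these two roots. The sum
$y_1+y_2$ is fixed by the stabilizer of $x$ and is integral over $k[u]$, so it
lies in $k[x]$. It divides $h(y_1)+h(y_2)\in k^*$ in the integral closure of
$k[u]$, so it is constant. But the first factor $A_\ell$ of the socle moves
$y_1$ and fixes $y_2$.
\end{proof}

Theorem~\ref{groups} and Propositions \ref{affine}, \ref{cross} and
\ref{product} together prove the first assertion of Theorem~\ref{main}.

\section{Constructing polynomials}

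In this section we prove the converse assertion of Theorem~\ref{main}. For large
$n$ the actions in Table~A are primitive (see \cite{KL,BHR} for the almost simple
groups in rows 4--6). So it suffices to find polynomials with the required
socle and action. By the Bertini--Noether theorem, a monodromy group which
occurs over an algebraically closed extension of $k$ also occurs over $k$. We
may therefore use independent transcendentals $a_i$ as coefficients. The
monodromy group is then a transitive normal subgroup of the Galois group over
$k(\{a_i\},u)$.

\subsection{Rows 1 and 2, and the affine groups}

By Dickson's theorem on invariants, the generic $\F_q$-linear polynomial of
degree $q^m$ has group $\GL_m(q)$, and adding a generic constant term gives
$\AGL_m(q)$. Hence for
\[f=X^n+\sum_{i=1}^{n-1}a_iX^i,\qquad f=\sum_{i=1}^ma_iX^{(q^i-1)/(q-1)},\qquad
  f=X^{q^m}+\sum_{i=0}^{m-1}a_iX^{q^m-q^i},\]
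the group of $f(X)-u$ over $k(\{a_i\},u)$ is $S_n$, $\PGL_m(q)$ and $\AGL_m(q)$
respectively. (In the last case, replace $X$ by $1/X$.) This gives rows 1 and
2. In the last case, the inertia group at infinity is transitive on the nonzero
roots of $uX^{q^m}-\sum a_iX^{q^i}$, and acts tamely on them. So the linear part
of the monodromy group is a normal subgroup of $\GL_m(q)$ containing a Singer
cycle, and hence equals $\GL_m(q)$.

\subsection{Rows 3 and 7}

Let $p$ be odd, and let $h$ be either $X^q+X^2+1$ or $X^{2q}+X^2+X+1$. Write
$\ell=\deg(h)$. With $s=y_1+y_2$ and $d=y_1-y_2$, the quotient
$(h(y_1)-h(y_2))/d$ is $d^{q-1}+s$ or $s^qd^{q-1}+s+1$. Both are irreducible, so
the monodromy group of $h$ is doubly transitive. The derivative of $h$ is
linear, and the unique critical value is $1$. So the group contains a
transposition, and hence is $S_\ell$.

Put $u=z^2$, and choose $y_1,y_2$ with $h(y_1)=z$ and $h(y_2)=-z$. The group of
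$h(X)^2-u$ over $k(z)$ is a subdirect product in $S_\ell\times S_\ell$. Inertia
at $z=1$ gives a transposition in just one factor. So this group is
$S_\ell\times S_\ell$, and the group over $k(u)$ is $S_\ell\wr S_2$. The relation
$h(y_1)+h(y_2)=0$ reads
\[s^q+s^2-2y_1y_2+2=0\qquad\text{or}\qquad
  (y_1^2+y_2^2)^q+(y_1^2+y_2^2)+s+2=0.\]
So every symmetric polynomial in $y_1$ and $y_2$ lies in $k[x]$, where $x=s$ or
$x=y_1^2+y_2^2$ respectively. In particular $u=-h(y_1)h(y_2)$ is a polynomial in
$x$, and $k(x)$ is the fixed field of the stabilizer of $\{y_1,y_2\}$. This gives
row 7. For $\ell=q$, the polynomial expressing $4u$ is \eqref{example}.

For row 3, let $y_1\ne y_2$ be roots of $h(X)-u$. Then
$u=(y_1h(y_2)-y_2h(y_1))/(y_1-y_2)$ is a symmetric polynomial in $y_1$ and $y_2$.
If $p$ is odd, take $h=X^q+X^2+1$. Then $s=-d^{q-1}$, so the symmetric
polynomials form the ring $k[d^2]$. If $p=2$, take $h=X^q+X^3$. Then
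$y_1y_2=s^{q-1}+s^2$, so the symmetric polynomials form the ring $k[s]$, and
$u=f(s)$ for a polynomial $f$ which does not depend on the pair. As $f(X)-u$ is
irreducible and $s$ determines the pair, the group of $h$ is transitive on
$2$-subsets. Inertia over $0$ gives a $3$-cycle, so this group contains $A_q$.

\subsection{Rows 4, 5 and 6}

Fix $d\ge1$ and $a_1,\dots,a_d\in k$ with $a_d\ne0$. Put $Y=X^{q^d}$ and
\[\Lambda(X)=\sum_{i=1}^d\bigl(a_i^{q^i}X^{q^{d+i}}-a_iX^{q^{d-i}}\bigr),\qquad
  Q_0(X)=\sum_{i=1}^d\sum_{j=0}^{i-1}\bigl(a_iX^{q^d+q^{d-i}}\bigr)^{q^j}.\]
Then $Q_0^q-Q_0=Y\Lambda$. Identities of this kind underlie Abhyankar's
equations \cite{Ab3}. Note that $Q_0$ has degree $q^{d-1}(q^d+1)$ and is
divisible by $XY$.

Let $(W,Q_W)$ be a quadratic space over $\F_q$ whose polar form $(\ ,\ )$ is
nondegenerate. Let $k'\supseteq k$ be algebraically closed, and write
$Z\mapsto Z^{(q)}$ for the Frobenius map on $W\otimes k'$. For
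$y\in W\otimes k'$, let $V_y$ be the set of pairs
$(X,Z)\in k'\times(W\otimes k')$ satisfying
\begin{equation}
\label{system}
Z^{(q)}-Z=Yy,\qquad\Lambda(X)+(Z,y)+Q_W(y)Y=0.
\end{equation}

\begin{lemma}
The set $V_y$ is an $\F_q$-space of dimension $2d+\dim W$, and
$Q=Q_0(X)+Q_W(Z)$ is an $\F_q$-valued quadratic form on it with nondegenerate
polar form. Specializing $y$ induces an isometry.
\end{lemma}

\begin{proof}
By \eqref{system} we have $Q_W(Z)^q=Q_W(Z+Yy)=Q_W(Z)-Y\Lambda(X)$, so $Q^q=Q$.
Give $X$ weight $1$ and the coordinates $Z_i$ of $Z$ weight $q^d$. The leading
monomials in \eqref{system} are then the $Z_i^q$ and $X^{q^{2d}}$. The Jacobian
determinant is $\pm a_d$. So \eqref{system} defines a finite \'etale cover of
the $y$-space, of degree $q^{2d+\dim W}$. This gives the dimension and the last
assertion.

It remains to check nondegeneracy for $y=0$, where $V_0=\ker\Lambda\perp W$. Fix
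a nonzero $X'\in\ker\Lambda$. The polar form of $Q_0$ at $(X,X')$ is a polynomial
in $X$ of degree at most $q^{2d-1}$, with nonzero linear term. So it does not
vanish on all of $\ker\Lambda$.
\end{proof}

Let $\Gamma\subseteq W\otimes k$ be a smooth curve on which a subgroup $H$ of
$\mathrm O(W)$ acts faithfully, with $k(\Gamma)^H=k(u)$. Let $y$ be a generic
point of $\Gamma$, and put $V=V_y$. If $\sigma$ lies in the absolute Galois group
of $k(u)$, then $\sigma y=\gamma y$ for some $\gamma\in H$. We let $\sigma$ act
on $V$ by $(X,Z)\mapsto(\sigma X,\gamma^{-1}\sigma Z)$. This is an action by
isometries; call its image $\tilde G$.

If $\gamma\in H$ fixes a point $y_0\in\Gamma$, then $\gamma$ comes from an
element of an inertia group over $y_0$. Under the specialization
$V\cong V_{y_0}$, it follows that
\begin{equation}
\label{inertia}
\text{$\tilde G$ contains the map $(X,Z)\mapsto(X,\gamma^{-1}Z)$.}
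\end{equation}

In the next three cases we take $a_d=1$ and all other $a_i=0$. We put
$R=1-Q_0(X)$, and we express $u$ as a polynomial $\tilde f(X)$ for any
$(X,Z)\in V$ with $Q=1$. For such a vector, $Q_W(Z)=R$.

\emph{Row 4 with $q$ odd.} Take $d=m$ and $W=\F_q$, with $Q_W(Z)=Z^2$. Let
$\Gamma$ be the whole line, with $H=\{\pm1\}$ and $u=y^2$. Squaring the equation
$Yy=Z^q-Z$ gives
\[\tilde f=R\,\bigl(R^{(q-1)/2}-1\bigr)^2/Y^2.\]
This is a polynomial in $X^2$, of degree $q^m(q^m-1)$ in $X$.

\emph{Row 5.} Take $d=m-1$, and let $W$ be $\F_{q^2}$ with the norm form. In
suitable coordinates on $W\otimes k'$, we have $Q_W(Z)=Z_1Z_2$ and
$Z^{(q)}=(Z_2^q,Z_1^q)$. Let $\Gamma$ be the curve $y_1y_2=1$, with
$H=\mathrm O(W)$ and $u=y_1^{q+1}+y_2^{q+1}$. Put $U_i=Z_i^{q+1}$. Then
$Yy_1=(U_2-R)/Z_2$ and $Yy_2=(U_1-R)/Z_1$. Hence
\[U_1U_2=R^{q+1},\qquad(U_1-R)(U_2-R)=RY^2,\qquad U_1+U_2=R^q+R-Y^2,\]
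and
\[Y^{q+1}\tilde f=\sum_{i=1}^2\frac{(U_i-R)^{q+1}}{U_i}
 =\sum_{i=1}^2\bigl(U_i^q-RU_i^{q-1}-R^q+U_i\bigr).\]
The right side is symmetric in $U_1$ and $U_2$, so it is a polynomial in $X$. At
$X=0$, the two quantities $U_i-R$ have sum divisible by $Y$ and product divisible
by $Y^2$. So each vanishes at least to the order of $Y$, and $\tilde f$ is a
polynomial. At $X=\infty$ the $U_i$ grow like $R^q$ and $R$. So
\[\deg\tilde f=q^2\deg R-(q+1)q^d=q^{m-1}(q^m-1).\]
If $q$ is odd then $\tilde f$ is a polynomial in $X^2$.

\emph{Row 6.} Take $d=2m-1$ and the same $W$. Let $\Gamma$ be the line $y_2=0$,
let $H$ be the group of multiplications by elements of norm $1$, and let
$u=y_1^{q+1}$. Now $Z_2=Z_1^q$ and $Yy_1=Z_1^{q^2}-Z_1$, so
\[\tilde f=R\,\bigl(R^{q-1}-1\bigr)^{q+1}/Y^{q+1}.\]
This is a polynomial in $X^{q+1}$, of degree $q^{2m-1}(q^{2m}-1)$ in $X$. Since
$d$ is odd, the rule $\lambda\cdot(X,Z_1,Z_2)=(\lambda X,\lambda^qZ_1,\lambda Z_2)$
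makes $V$ an $\F_{q^2}$-space of dimension $2m$, on which $\tilde G$ acts
linearly. Also $Q(\lambda v)=\lambda^{q+1}Q(v)$. So $Q$ comes from a hermitian
form, and $\tilde G\le\mathrm{GU}_{2m}(q)$.

We now identify the group in these three cases. The coordinate $X$ is injective
on $V$, because $X=0$ forces $Z\in W$ and $(Z,y)=0$, and so $Z=0$. Thus the set
$\Sigma$ of vectors with $Q=1$ embeds in the set of roots of $\tilde f(X)-u$. In
a nondegenerate space of dimension $2j+1$ or $2j$, the number of vectors with
$Q=1$ is $q^j(q^j\pm1)$ or $q^{j-1}(q^j\pm1)$ respectively. In each case
$\deg\tilde f$ is the smaller of the two possible values. So the embedding is a
bijection, and $\tilde G$ is transitive on $\Sigma$. It also follows that $V$ has
plus type in row 5, and that the vectors of $\Sigma$ are orthogonal to
hyperplanes of minus type in row 4.

In rows 4 and 5, the reflection of $W$ in the vector $1$ lies in $H$ and has a
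fixed point on $\Gamma$. (For even $q$, a reflection means an orthogonal
transvection.) By \eqref{inertia}, $\tilde G$ contains the reflection in some
vector of $\Sigma$, and hence in every vector of $\Sigma$. In row 6 the group $H$
fixes $y_0=0$, so in the same way $\tilde G$ contains all unitary
quasi-reflections. In each case these elements generate a noncentral normal
subgroup of the full isometry group. For large $n$, it follows that $\tilde G$
contains $\Omega(V)$ or $\mathrm{SU}(V)$ respectively.

Finally write $\tilde f(X)=f(X^a)$, where $a$ is $2$, $\gcd(2,q-1)$ or $q+1$ in
the three cases. The roots of $f(X)-u$ correspond to the $1$-spaces spanned by
vectors of $\Sigma$. So $f$ has the required socle and action.

\emph{Row 4 with $q$ even.} Write $q=2^e$. Take $d=m$, and let the $a_i$ be
independent transcendentals. Let $W$ have basis $w,w'$, with
$Q_W(zw+z'w')=z^2+zz'$. Take $y=uw$ and $H=1$. Then \eqref{system} becomes
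\[z^q+z=uY,\qquad z'\in\F_q,\qquad\Lambda(X)+uz'+u^2Y=0.\]
The vector $(0,w)\in V$, which we again call $w$, is nonsingular and is fixed by
$\tilde G$. Consider the vectors $v\in V$ with $Q(v)=0$ and $z'=(v,w)=1$. They
satisfy $z^2+z=Q_0(X)$, so $u=f(X)$ where
\[f=\frac1Y\sum_{i=0}^{e-1}Q_0(X)^{2^i}.\]
This is a polynomial of degree $q^m(q^m-1)/2$. The coordinate $X$ determines the
pair $\{v,v+w\}$. The group $\Sp_{2m}(q)$ of the space $w^\perp/\langle w\rangle$
permutes these pairs as it permutes the $q^m(q^m\pm1)/2$ cosets of
$\mathrm O^\pm_{2m}(q)$, where the sign is the type of $V$. As before, the sign
must be minus, and the pairs correspond bijectively to the roots of $f(X)-u$.

The space $w^\perp/\langle w\rangle$ is the set of roots of
$\Lambda_m:=\Lambda(X)+u^2Y$. Let $G^{(m)}\le\Sp_{2m}(q)$ be the Galois group of
this polynomial over $k(a_1,\dots,a_m,u)$. It is transitive on the nonzero roots,
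since $\Lambda_m/X$ is separable and is irreducible as a polynomial in $X$ and
$u^2$. Modulo $a_m$, the polynomial $\Lambda_m(X)$ becomes $\Lambda_{m-1}(X^q)$.
So a decomposition group at $a_m=0$ maps onto $G^{(m-1)}$, and the inertia group
lies in the kernel. By the Newton polygon, exactly $q-1$ roots have valuation
$1/(q-1)$, and the inertia group permutes them transitively. Hence $G^{(m-1)}$ is
a section of the stabilizer of a nonzero root, so $(q^{2m}-1)|G^{(m-1)}|$ divides
$|G^{(m)}|$. By induction, the index of $G^{(m)}$ in $\Sp_{2m}(q)$ is a power of
$2$. For large $n$ the group $\Sp_{2m}(q)$ is simple, so it equals $G^{(m)}$ by
Theorem~\ref{orders}. The monodromy group of $f$ is a nontrivial normal subgroup
of $G^{(m)}$, and so it is $\Sp_{2m}(q)$. This completes the proof of
Theorem~\ref{main}.

\appendix
\section*{Appendix. Results about finite groups}
\setcounter{thm}{0}
\renewcommand{\thethm}{A.\arabic{thm}}

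Here $L$ denotes a nonabelian finite simple group. We use the O'Nan--Scott
theorem \cite[Ch.~4]{DM} in the following form.

\begin{thm}
\label{onan}
A finite primitive group $G$ satisfies one of the following:
\begin{enumerate}
\item $G$ is affine or almost simple;
\item $G\le\Aut(L)\wr S_t$ has diagonal type: its socle is $L^t$ with $t\ge2$,
and it acts on $L^{t-1}$, where an element $(a_1,\dots,a_t)\in G$ has all $a_i$
in one coset of $L$ and acts by $(x_i)\mapsto(a_ix_ia_t^{-1})$;
\item $G\le\Sym(\Delta)\wr S_t$ acts on $\Delta^t$, where $t\ge2$ and $|\Delta|$
is a power of $|L|$;
\item $G\le K\wr S_t$ has socle $L^t$, acts on $\Delta^t$ with $t\ge2$, and is
transitive on the coordinates; here $K$ is the group induced on $\Delta$ by the
stabilizer of a coordinate, and it is primitive with socle $L$.
\end{enumerate}
\end{thm}

The next result is \cite[Thm.~1.1 and Props.~4.1, 4.3]{LX}, with the sporadic
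factorizations omitted.

\begin{thm}[Li--Xia]
\label{lx}
The following hold for all but finitely many almost simple groups $G$, where $L$
is the socle of $G$.
\begin{enumerate}
\item[(a)] If $G$ acts primitively and has a solvable transitive subgroup, then
$L$ and its action are as in one of rows 1--6 of Table~A, with $q$ replaced by
some prime power $r$.
\item[(b)] If $G=AB$ with $A$ and $B$ solvable, then $L=\PSL_2(r)$. After
possibly interchanging $A$ and $B$, the group $A\cap L$ has a normal subgroup of
order $r$, and $|B\cap L|\le2(r+1)$.
\end{enumerate}
\end{thm}

For the three assertions of the next theorem, see \cite{KLST}, \cite{GMPS} and
\cite{Gu1} respectively.

\begin{thm}
\label{orders}
We have $|L|_p<|L|^{1/2}$ for every prime $p$. The largest order of an element of
$\Aut(L)$ is $o(|L|^{1/2})$ as $|L|\to\infty$. A simple group $\Sp_{2m}(2^e)$ has
no proper subgroup whose index is a power of $2$.
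\end{thm}

Finally, we use three results about linear groups.

\begin{thm}
\label{linear}
Let $n$ be a power of a prime $s$, and let $H$ be a group of\/ $\F_s$-linear
automorphisms of\/ $\F_n$.
\begin{enumerate}
\item[(a)] \emph{(Kantor \cite{Ka})} If $H\supseteq\F_n^*$, then
$\GL_m(q)\le H\le\GammaL_m(q)$ for some $q$ and $m$ with $q^m=n$.
\item[(b)] \emph{(McConnel \cite{Mc})} If $H$ preserves every coset of some
proper subgroup of\/ $\F_n^*$, then $H\le\GammaL_1(n)$.
\item[(c)] \emph{(Huppert \cite{Hu})} If $n>23^2$, and $H$ is solvable and
transitive on $\F_n^*$, then $H$ is conjugate to a subgroup of\/ $\GammaL_1(n)$.
\end{enumerate}
\end{thm}

\end{document}
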